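\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[Proposition]{Lemma}
\newtheorem{prop}[Proposition]{Proposition}
\newtheorem{cor}[Proposition]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title{Noncrossing Partitions of Large Type Form a Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a Coxeter group of finite rank in which no two simple generators commute, and let $c$ be any Coxeter element. We prove that the noncrossing partition poset $[1,c]$ is a lattice. Hence every dual Artin group of large type has a Garside structure. Among these groups, the lattice property was known in rank at most three and for universal Coxeter groups. The proof studies how roots move when the invariant symmetric form is perturbed by an infinitesimal skew-symmetric one.
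\end{abstract}

\maketitle

Let $W$ be a Coxeter group with simple generators $s_1, \ldots, s_n$, and let $c=s_1 \cdots s_n$. Write $\ell_T(w)$ for the least number of reflections with product $w$, and put $v \leq w$ if $\ell_T(v)+\ell_T(v^{-1}w)=\ell_T(w)$. The interval $[1,c]$ is the poset of \emph{noncrossing partitions}. Deciding when it is a lattice is one of the basic problems in the dual approach to Artin groups; see Paolini's survey \cite{Pao}. It is a lattice for finite $W$, by work of Bessis \cite{Bes1} and of Brady and Watt \cite{BW}. Digne \cite{Dig1, Dig2} and McCammond \cite{McC} settled the affine case, where the answer is positive only for $\tilde{C}_n$, for $\tilde{G}_2$, and for certain Coxeter elements of $\tilde{A}_n$. Bessis \cite{Bes2} proved the lattice property for universal Coxeter groups, and Delucchi, Paolini and Salvetti \cite{DPS} proved it in rank three. These are the positive cases in the recent account of Gobet \cite{Gob}.

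The group $W$ is of \emph{large type} if the order $m_{ij}$ of $s_i s_j$ is at least $3$ (possibly infinite) for all $i \neq j$. We settle the problem for this whole class, with no restriction on the rank or on how the labels $m_{ij}$ are mixed.

\begin{theorem} \label{Main}
Let $W$ be a Coxeter group of finite rank and of large type, and let $c$ be any Coxeter element of $W$. Then $[1,c]$ is a lattice.
\end{theorem}

By the theory of interval groups (see \cite[Section 2]{PS}), the dual Artin group of $(W,c)$ is then a Garside group, in the sense which allows infinitely many atoms. In particular the dual monoid embeds in it, and the interval complex of $[1,c]$ is a classifying space for it. O'Brien \cite{OB} has shown that the dual Artin group is the ordinary Artin group when all $m_{ij} \geq 4$; see \cite{BDM} for the status of that question. Some hypothesis on commuting generators is needed in Theorem~\ref{Main}: the lattice property fails for a bipartite Coxeter element of $\tilde{A}_3$, where two pairs of generators commute. We do not decide the case of exactly one commuting pair.

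The proof uses the skew-symmetric form $\omega_c$ of Speyer \cite{Spe}, together with other skew forms which are likewise obtained from triangular matrices. In large type, any such form can be added to the invariant symmetric form, to first order, without breaking the Coxeter relations. Each root then acquires a velocity. We show that a certain pairing with this velocity is a sum of terms of one sign and is also zero, and we use $\omega_c$ to analyze the case of equality.

\section{Conventions regarding Noncrossing Partitions} \label{conventions}

In this section and the next, $W$ is any Coxeter group of rank $n$. Let $V$ be a real vector space with basis $\alpha_1, \ldots, \alpha_n$. Define a symmetric form by $B(\alpha_i,\alpha_i)=2$ and $B(\alpha_i,\alpha_j)=-b_{ij}$, where $b_{ij}=2\cos(\pi/m_{ij})$ if $m_{ij}$ is finite and $b_{ij}$ is any number $\geq 2$ otherwise. So large type means that every $b_{ij}$ is positive. We use the standard facts about roots \cite{Hum}, and we write $t_x$ for the reflection in a root $x$. A vector $x=\sum x_i \alpha_i$ has \emph{support} $\supp x=\{\alpha_i : x_i \neq 0\}$ and \emph{height} $h(x)=\sum x_i$. A positive root has height at least $1$, because $2=B(x,x) \leq 2h(x)^2$. In rank two, every nonzero coordinate of a positive root is at least $1$.

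By a \emph{factorization} of $w$ we mean a list of $\ell_T(w)$ reflections with product $w$. A \emph{Hurwitz move} replaces adjacent entries $(t,t')$ by $(tt't,t)$, or undoes such a replacement. These moves show that $v \leq w$ if and only if $v$ is the product of a subsequence of a factorization of $w$, and that the subsequence may be taken to be a prefix or a suffix. The interval $[v,w]$ is isomorphic to $[1,v^{-1}w]$, and conjugation by $c$ is an automorphism of $[1,c]$. We quote three results.

\begin{enumerate}
\item[(A)] (Dyer \cite{Dy2}.) The number $\ell_T(w)$ is the least number of letters which must be deleted from a given reduced word for $w$ to leave a word for the identity. In particular, $\ell_T(c)=n$.
\item[(B)] (Igusa and Schiffler \cite{IS}.) Any two factorizations of $c$ are related by Hurwitz moves.
\item[(C)] (Wegener \cite{Weg}.) Let $w \leq c$ have $\ell_T(w)=r$, and let $W_w$ be the subgroup generated by the reflections $t \leq w$. Every factorization of $w$ generates $W_w$. The reflection subgroup $W_w$ has $r$ canonical Coxeter generators, and $w$ is their product in some order.
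\end{enumerate}

In (C), let $\Pi_w=(\gamma_1,\ldots,\gamma_r)$ list the positive roots of the canonical generators in such an order, and let $V_w$ be their span. By \cite{Dy1}, the numbers $B(\gamma_i,\gamma_j)$ are of the kind allowed above, and every positive root of $W_w$ is a nonnegative combination of $\Pi_w$.

For a positive root $x$ we write $x \leq w$ to mean $t_x \leq w$. For distinct positive roots we write
$$x \perp y \quad \text{if} \quad t_y t_x \leq c.$$
This is equivalent to ``$x \leq c$ and $y \leq ct_x$'', and also to ``$y \leq c$ and $x \leq t_yc$''. The relation is not symmetric.

The \emph{Euler form} $E$ is the bilinear form with $E(\alpha_i,\alpha_j)$ equal to $-b_{ij}$, $1$ or $0$ according as $i<j$, $i=j$ or $i>j$. Thus $B(x,y)=E(x,y)+E(y,x)$, while
$$\omega_c(x,y)=E(x,y)-E(y,x)$$
is the skew form of \cite{Spe}. Call a list $\gamma_1, \ldots, \gamma_r$ \emph{triangular} if $E(\gamma_i,\gamma_i)=1$ for all $i$ and $E(\gamma_i,\gamma_j)=0$ for $i>j$. The positive roots which $c$ makes negative are the roots $\pi_j=s_n \cdots s_{j+1}\alpha_j$; we call them \emph{projective}. The positive roots $\iota_j=-c\pi_j=s_1 \cdots s_{j-1}\alpha_j$ are called \emph{injective}. The following facts are well known; compare \cite{RS}.

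\begin{prop} \label{Euler}
For all vectors $x$ and $y$ in $V$:
\begin{enumerate}
\item The roots of any factorization of $c$ form a triangular basis of $V$.
\item $E(\pi_j,y)=y_j=E(y,\iota_j)$.
\item $E(x,y)=-E(y,cx)$.
\end{enumerate}
\end{prop}

\begin{proof}
On a triangular list, a Hurwitz move replaces $(\gamma,\gamma')$ by $(\gamma'-e\gamma,\gamma)$ or by $(\gamma',\gamma-e\gamma')$, up to signs, where $e=E(\gamma,\gamma')$. The new list is triangular, so (1) follows from (B). Let $c'$ be $c$ with $s_j$ omitted. Applying (1) to $c=c't_{\pi_j}=t_{\iota_j}c'$ gives (2). By (2), statement (3) holds for $x=\pi_j$, and the $\pi_j$ are a basis.
\end{proof}

So $x \perp y$ implies $E(x,y)=0$. Moreover, $V_{ct_x}$ is the kernel of $E(x,\cdot)$ and $V_{t_yc}$ is the kernel of $E(\cdot,y)$.

We will use two principles freely. First, for $w \leq c$, the interval $[1,w]$ is the noncrossing partition poset of $(W_w,w)$, and $E$ restricts to its Euler form on $V_w$. So every definition and result may be applied \emph{in $w$}. For example, $\supp_w x$ is the support of $x \in V_w$ with respect to $\Pi_w$. Second, replacing $c$ by $c^{-1}$ transposes $E$, reverses $\perp$ and exchanges projective and injective roots. So every result has a \emph{dual}.

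\begin{lemma} \label{parabolic}
Let $x \leq c$, let $J$ be a set of simple roots containing $\supp x$, and let $c_J$ be the corresponding subword of $c$. Then $x \leq c_J$. In particular, $x_j=0$ implies $\pi_j \perp x$.
\end{lemma}

\begin{proof}
By induction we may assume that $J$ omits only $\alpha_j$. By (A), we have $\ell_T(s_jg)=1+\ell_T(g)$ for $g$ in the standard parabolic subgroup $W_J$. Write $c=as_jb$. Since $\ell_T$ is invariant under conjugation,
$$n-1=\ell_T(ct_x)=\ell_T(s_jbt_xa)=1+\ell_T(bt_xa)=1+\ell_T(c_Jt_x). \qedhere$$
\end{proof}

\section{Splittings} \label{splittings}

This section gives root-theoretic versions of several facts about exceptional representations of quivers. They are Schofield's induction (see \cite{Rin}), its relation to stability (see \cite{DW}), and the faithfulness of sincere exceptional modules. We include proofs, since we need these facts for non-crystallographic groups.

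Let $x \leq c$. A \emph{splitting} of $x$ is an element $w \leq c$ with $\ell_T(w)=2$ such that $x \leq w$ and $x \notin \Pi_w$. If $\Pi_w=(q,p)$, we call $p$ the \emph{lower root} of the splitting. We have $p \perp q$, and $x=ap+a'q$ with $a, a' \geq 1$. In particular,
\begin{equation} \label{drop}
h(p)+h(q) \leq h(x).
\end{equation}
Since heights are at least $1$, this allows induction on the integer part of the height.

\begin{prop} \label{split}
Let $x \leq c$.
\begin{enumerate}
\item The root $x$ has exactly $|\supp x|-1$ splittings. Their lower roots, together with $x$, form a basis of the span of $\supp x$.
\item Let $y$ be a vector with $E(x,y)=0$. Up to positive factors, the coordinates of $y$ with respect to $\Pi_{ct_x}$ are the numbers $E(p,y)$, for the lower roots $p$ of the splittings of $x$, and the numbers $y_j$, for those $j$ with $x_j=0$.
\item Let $x \perp y$, and let $w$ be a splitting of $x$ with lower root $p$. Then $E(p,y) \geq 0$, with equality if and only if $w \leq t_yc$.
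\end{enumerate}
\end{prop}

\begin{proof}
Put $u=ct_x$. The elements of length two between $t_x$ and $c$ are the products $w=t_zt_x$ with $z \leq u$. We claim that $w$ is a splitting if and only if the root $t_xz$ is negative. If $x \in \Pi_w$, then $t_xz$ is positive. Conversely, suppose that $z'=t_xz$ is positive. Then $w=t_xt_{z'}$ and $wz'=-z$, so $z'$ is projective in $w$. Now $E(z',x)=0$ says that a coordinate of $x$ in $w$ vanishes, so $x \in \Pi_w$.

Next we find the roots $z$ which are projective in $u$, that is, those for which $uz=c(t_xz)$ is negative. Suppose that $t_xz$ is negative. Then $E(-t_xz,z)=-1$, so $-t_xz$ is not projective in $c$, and $z$ is projective in $u$. Suppose instead that $t_xz$ is positive. Then $z$ is projective in $u$ exactly when $t_xz=\pi_j$ for some $j$, and in that case $x_j=E(t_xz,x)=0$. Every $j$ with $x_j=0$ arises in this way: the root $t_x\pi_j$ is positive, having $j$th coordinate $1$, and it lies below $u$ because $\pi_j \perp x$.

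So the $n-1$ projective roots of $u$ consist of one root $z$ for each splitting $t_zt_x$ and the roots $t_x\pi_j$ with $x_j=0$. Together with $x$, they are linearly independent. For a splitting, the pairs $\{x,z\}$ and $\{x,p\}$ span the same plane, and $\supp p \subseteq \supp x$. This proves (1).

The coordinates of $y \in V_u$ are the numbers $E(z,y)$ with $z$ projective in $u$. We have $E(t_x\pi_j,y)=E(\pi_j,y)=y_j$. For a splitting, write $z=kp+k'x$, so that $E(z,y)=kE(p,y)$. Taking $y=z$ shows that $k>0$, since $E(p,z)$ is the coefficient of $p$ when $z$ is written in terms of $p$ and $q$. This proves (2) and the inequality in (3). If equality holds in (3), then Lemma~\ref{parabolic}, applied in $u$, gives $z \leq t_yu$, so $w \leq t_yc$. The converse is clear.
\end{proof}

\begin{cor} \label{count}
If $x \perp y$, then $|\supp_{t_yc}x|+|\supp_{ct_x}y|=|\supp x \cup \supp y|$.
\end{cor}

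\begin{proof}
By part (1) in $t_yc$, exactly $|\supp_{t_yc}x|-1$ of the $|\supp x|-1$ splittings of $x$ lie below $t_yc$. By (2) and (3), the nonzero coordinates of $y$ in $ct_x$ correspond to the other splittings and to the elements of $\supp y \setminus \supp x$.
\end{proof}

Call a pair $x \perp y$ \emph{elementary} if $x$ and $y$ lie in the span of two simple roots. If the pair is not elementary, then one of the two terms on the left in Corollary~\ref{count} is at least $2$. So $x$ has a splitting below $t_yc$, or $y$ has a splitting below $ct_x$. In the first case $x=ap+a'q$ with $p \perp y$ and $q \perp y$, and the second case is similar. By \eqref{drop}, repeating this step ends in elementary pairs. We call this process \emph{descent}.

\begin{prop} \label{flag}
If $x \perp y$ and $x, y \leq v \leq c$, then $t_yt_x \leq v$.
\end{prop}

\begin{proof}
We use induction on $h(x)+h(y)$, for all $v$ at once. We must show that $y \leq vt_x$. Apply Proposition~\ref{split}(2) in $v$ and Proposition~\ref{split}(3) in $c$. They show that $y$ is a nonnegative combination of $\Pi_{vt_x}$. If only one root occurs in this combination, then it equals $y$ and we are done.

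Otherwise, at least two roots occur. Each is a positive root of both $W_v$ and $W_{ct_x}$, so each lies in the span of $\supp_v y$ and in the span of $\supp_{ct_x}y$. These two spans therefore meet in more than a line. By Proposition~\ref{split}(1), applied in $v$, in $ct_x$ and in $c$, they are spanned by $y$ and two subsets of a single set of lower roots, and this set is linearly independent modulo $y$. So $y$ has a splitting $w=t_qt_p$ below both $v$ and $ct_x$. By induction for the pairs $x \perp p$ and $x \perp q$, we have $p, q \leq vt_x$. By induction for the pair $p \perp q$, we have $w \leq vt_x$. Hence $y \leq vt_x$.
\end{proof}

\begin{lemma} \label{signs}
Let $x \perp y$, and let $\alpha_k$ be a simple root.
\begin{enumerate}
\item If $E(x,\alpha_k)>0$, then $E(\alpha_k,y) \leq 0$.
\item If $E(y,\alpha_k)>0$, then $E(x,\alpha_k) \geq 0$.
\item If $E(\alpha_k,x)>0$, then $E(\alpha_k,y) \geq 0$.
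\end{enumerate}
\end{lemma}

\begin{proof}
Statement (3) is dual to (2). A counterexample to (1) or (2) consists of one strict linear inequality on $x$ and one on $y$. Such an inequality passes to at least one root of a splitting. So, by descent, we may assume that $x$ and $y$ lie in the span of $\alpha_i$ and $\alpha_j$, with $i<j$. The hypothesis then forces $k \in \{i,j\}$, and we have
$$0=E(x,y)=x_iE(\alpha_i,y)+x_jy_j=x_iy_i+y_jE(x,\alpha_j).$$
Note that $x_i=E(x,\alpha_i)$ and $y_j=E(\alpha_j,y)$. If (1) fails, then one of these two expressions is positive. If (2) fails, then $k=j$ and $y_j>0$, so the last expression forces $y_i>0$. But then $1=E(y,y)=y_i^2+y_jE(y,\alpha_j)>y_i^2 \geq 1$.
\end{proof}

\begin{cor} \label{zero}
If $x \leq c$ and $E(x,\alpha_k)=0$, then $\alpha_k \in \Pi_{ct_x}$.
\end{cor}

\begin{proof}
Let $t_qt_p$ be a splitting of $x$. If $E(p,\alpha_k)<0$ then $E(q,\alpha_k)>0$, which contradicts Lemma~\ref{signs}(2) for the pair $p \perp q$. So, by Proposition~\ref{split}(2), the simple root $\alpha_k$ is a nonnegative combination of the positive roots in $\Pi_{ct_x}$. It must be one of them.
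\end{proof}

A linear form $\theta$ is \emph{stable for $x$} if $\theta(x)=0$ and $\theta(p)>0$ for the lower root $p$ of every splitting of $x$.

\begin{lemma} \label{stable}
Let $x \leq c$ be a root which is not simple, let $J=\supp x$, and let $\theta$ be stable for $x$.
\begin{enumerate}
\item On the span of $J$, the form $\theta$ is a combination, with strictly positive coefficients, of the forms $E(\cdot,y)$ for $y \in \Pi_{c_Jt_x}$. Their common kernel on that span is $\RR x$.
\item If $E(x,\alpha_k)>0$, then $\theta(\alpha_k)<0$. If $E(\alpha_k,x)>0$, then $\theta(\alpha_k)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $E$ is nondegenerate on the span of $J$, so there we have $\theta=E(\cdot,z)$ with $E(x,z)=0$. Now (1) is Proposition~\ref{split}(2) in $c_J$. Either hypothesis in (2) forces $\alpha_k \in J$, and $\alpha_k \notin \RR x$. So (2) follows from (1) and parts (1) and (3) of Lemma~\ref{signs}.
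\end{proof}

Finally, we show that a root of full support in $ct_x$ cannot be small compared with $x$.

\begin{lemma} \label{height}
If $x \perp y$ and $\supp_{ct_x}y=\Pi_{ct_x}$, then $h(y)^2 \geq h(x)h(cx)+1$.
\end{lemma}

\begin{proof}
Put $u=ct_x$ and $\rho=\sum_j \pi_j$. Then $E(\rho,\cdot)=h$ and $E(x,\rho)=-h(cx)$. So $\rho'=\rho+h(cx)x$ lies in $V_u$, and $E(\rho',\cdot)=h$ on $V_u$. The vector $z=h(y)y-\rho'$ satisfies $E(z,y)=0$, so it lies in $V_{t_yu}$.

Let $\delta \in \Pi_{t_yu}$. Since $E(\delta,y)=0$ and $y$ has full support in $u$, the root $\delta$ is not projective in $u$. Proposition~\ref{Euler}(3), in $u$, gives
$$E(\delta,z)=-E(\delta,\rho')=E(\rho',u\delta)=h(u\delta)>0.$$
These numbers are the coordinates of $z$ in the basis of injective roots of $t_yu$. Therefore
$0 \leq h(z)=h(y)^2-h(x)h(cx)-h(\rho)$, and $h(\rho) \geq 1$.
\end{proof}

\section{The Deformation Lemmas} \label{deformations}

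From now on, $W$ is of large type. The goal of this section is the following result.

\begin{prop} \label{key}
Let $x, x' \leq v \leq c$, with $x \perp y$ and $x' \perp y$. Assume that, in $v$, the form $E(\cdot,y)$ is stable for both $x$ and $x'$. Assume also that $\supp_v x$ and $\supp_v x'$ either are disjoint, or meet in a single root which is neither $x$ nor $x'$. Then $x \perp x'$ or $x' \perp x$.
\end{prop}

We do not assume that $y \leq v$. The proof uses first order deformations of $V$, which are infinitesimal versions of Vinberg's representations with non-symmetric Cartan matrices \cite{Vin}.

Let $R=\RR[\eps]/(\eps^2)$, with the involution $\bar{\eps}=-\eps$, and let $\hat{V}=V \otimes R$. Given a real bilinear form $D$ on $V$, extend $E+\eps D$ to a form $\hat{E}$ on $\hat{V}$ which is conjugate-linear in the first variable and linear in the second. Explicitly,
$$\hat{E}(x+\eps \dot{x},\,y+\eps \dot{y})=E(x,y)+\eps\bigl(D(x,y)-E(\dot{x},y)+E(x,\dot{y})\bigr).$$
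Put $\hat{B}(a,b)=\hat{E}(a,b)+\overline{\hat{E}(b,a)}$. On $V$, this Hermitian form is $B$ plus $\eps$ times the skew form $D(a,b)-D(b,a)$. If $\hat{B}(a,a)=2$, then the \emph{reflection in $a$} is the isometry $z \mapsto z-\hat{B}(a,z)a$ of $\hat{B}$. It does not change when $a$ is multiplied by $\pm(1+k\eps)$, for $k \in \RR$.

\begin{lemma} \label{deform}
Let $\gamma_1, \ldots, \gamma_n$ be the roots of a factorization of $c$, and suppose that $D(\gamma_i,\gamma_j)=0$ for $i \geq j$. Then $W$ acts on $\hat{V}$ so that each $t_{\gamma_i}$ acts as the reflection in $\gamma_i$. Every reflection $t_x$ acts as the reflection in a vector $\hat{x}=x+\eps \dot{x}$, where $\dot{x}$ is unique modulo $\RR x$. For $x \leq c$ and for $x \perp y$ respectively, we have
\begin{align}
\omega_c(\dot{x},x)&=D(x,x), \label{norm} \\
E(\dot{x},y)&=D(x,y)+E(x,\dot{y}). \label{orth}
\end{align}
\end{lemma}

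\begin{proof}
The basis $\gamma_1, \ldots, \gamma_n$ is triangular for $\hat{E}$. Hurwitz moves act on such bases, replacing $(a,b)$ by $(b-ea,a)$ or $(b,a-\bar{e}b)$, where $e=\hat{E}(a,b)$. They preserve triangularity, and they act on the corresponding reflections in the usual way. By (B), some sequence of moves and sign changes leads to a triangular basis $\hat{\alpha}_1, \ldots, \hat{\alpha}_n$ with $\hat{\alpha}_i \equiv \alpha_i$ modulo $\eps$.

Fix $i<j$. Because $b_{ij} \neq 0$, we can write $\hat{B}(\hat{\alpha}_i,\hat{\alpha}_j)=-b_{ij}(1+d\eps)$. So the pair $\hat{\alpha}_i$, $(1-d\eps)\hat{\alpha}_j$ has the same Gram matrix as $\alpha_i$, $\alpha_j$. If $m_{ij}$ is finite, this matrix is invertible, and $\hat{V}$ is the direct sum of the span of the pair and its orthogonal complement. It follows that the reflections in the $\hat{\alpha}_i$ satisfy the Coxeter relations. This defines the action, and reversing the moves shows that $t_{\gamma_i}$ acts as claimed.

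If $x=g\alpha_i$, take $\hat{x}=g\hat{\alpha}_i$. The module $R\hat{x}$ is the image of $1-t_x$, which gives the uniqueness. By (B) again, the lifts of the roots of any factorization of $c$ are triangular for $\hat{E}$. Equations \eqref{norm} and \eqref{orth} are the coefficients of $\eps$ in $\hat{E}(\hat{x},\hat{x})=1$ and $\hat{E}(\hat{x},\hat{y})=0$.
\end{proof}

We call this \emph{the deformation by $D$ based at $\gamma_1, \ldots, \gamma_n$}. Two observations follow from the formula for a reflection. If $x$ is a root of the subgroup generated by $t_{\beta_1}, \ldots, t_{\beta_k}$, then $\hat{x}$ lies in the $R$-span of the $\hat{\beta}_i$. If, in addition, every $\dot{\beta}_i$ is zero and $D$ vanishes on the span of the $\beta_i$, then we may take $\dot{x}=0$.

\begin{cor} \label{large}
If $x \perp y$, then $B(x,y) \neq 0$. In particular, $W_w$ is of large type for every $w \leq c$.
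\end{cor}

\begin{proof}
Suppose that $B(x,y)=0$, so that $t_x$ and $t_y$ commute. Base a deformation with $D(y,x)=1$ at a factorization beginning with $t_y$, $t_x$. Then $t_x$ sends $y$ to $y+\eps x$. So $t_x$ does not preserve the image $Ry$ of $1-t_y$, a contradiction.
\end{proof}

Next comes the sign property of velocities.

\begin{lemma} \label{monotone}
Consider the deformation by $D$ based at the simple roots. Let $x \leq c$, let $\theta$ be stable for $x$, and suppose that $D(\alpha_i,\alpha_j) \leq 0$ for all $\alpha_i, \alpha_j \in \supp x$. Then $\theta(\dot{x}) \leq 0$, and equality implies that all of these entries of $D$ vanish.
\end{lemma}

\begin{proof}
There is nothing to prove if $x$ is simple. By Lemma~\ref{parabolic} we may assume that $x$ has full support. We claim that $E(\dot{z},y) \leq 0$ for every pair $z \perp y$.

The quantity $E(\dot{z},y)$ is linear in $y$. If $z=ap+a'q$ comes from a splitting $w \leq t_yc$, then $\hat{z} \in R\hat{p}+R\hat{q}$, so $\dot{z} \in a\dot{p}+a'\dot{q}+V_w$. Since $E(\cdot,y)$ vanishes on $V_w$, we get $E(\dot{z},y)=aE(\dot{p},y)+a'E(\dot{q},y)$. By descent, we may therefore assume that $z$ and $y$ lie in the span of $\alpha_i$ and $\alpha_j$, with $i<j$. Put $d=-D(\alpha_i,\alpha_j)/b_{ij} \geq 0$. The pair $\alpha_i$, $(1-d\eps)\alpha_j$ has the undeformed Gram matrix, so $\hat{z}=z_i\alpha_i+z_j(1-d\eps)\alpha_j$. Hence $E(\dot{z},y)=-dz_jy_j \leq 0$, as claimed.

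By Lemma~\ref{stable}(1), it follows that $\theta(\dot{x}) \leq 0$, and that equality forces $\dot{x} \in \RR x$. In that case \eqref{norm} gives $D(x,x)=\omega_c(\dot{x},x)=0$, since $\omega_c$ is skew-symmetric. All coordinates of $x$ are positive, so $D=0$.
\end{proof}

The last lemma supplies deformations for which equality does hold.

\begin{lemma} \label{bend}
Let $x, x' \leq v \leq c$, with $x \perp y$ and $x' \perp y$, and let $\Pi_v=(\gamma_1,\ldots,\gamma_r)$. Suppose that $D$ is a form on $V_v$ of one of the following two kinds, all entries not listed being zero.
\begin{enumerate}
\item $\gamma_1 \notin \supp_v x$, and $D(\gamma_1,\gamma_k)=E(x,\gamma_k)$ for $k>1$.
\item $\gamma_r \notin \supp_v x$, and $D(\gamma_k,\gamma_r)=E(\gamma_k,x)$ for $k<r$.
\end{enumerate}
Then $E(\dot{x}',y)=0$ in the deformation of $V_v$ by $D$ based at $\Pi_v$.
\end{lemma}

\begin{proof}
Put $i=1$ in case (1) and $i=r$ in case (2). Let $v'$ be the product $t_{\gamma_1} \cdots t_{\gamma_r}$ with the $i$th factor omitted. Then $v=t_{\iota}v'$, where $\iota$ is the $i$th injective root of $v$, and $x \leq v'$ by Lemma~\ref{parabolic}. Refine
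$$c=(cv^{-1}) \cdot t_{\iota} \cdot (v't_x) \cdot t_x$$
to a factorization of $c$. Let $\lambda$ be any linear form on $V$ which restricts to the $\gamma_i$-coordinate on $V_v$, and put
$$D_0(a,b)=\lambda(a)E(x,b).$$
We have $\lambda(x)=0$, and $E(x,\cdot)$ kills every root of our factorization except the last. So we may form the deformation of $V$ by $D_0$ based at this factorization. For now, velocities refer to this deformation.

The form $D_0$ vanishes on $V_{ct_x}$ and on $V_{v'}$. By (C), the groups $W_{ct_x}$ and $W_{v'}$ are generated by parts of our factorization. So we may take $\dot{y}=0$, $\dot{\iota}=0$, and $\dot{\gamma}_k=0$ for $k \neq i$. Equation \eqref{orth} for the pair $x' \perp y$ gives
\begin{equation} \label{vanish}
E(\dot{x}',y)=D_0(x',y)=\lambda(x')E(x,y)=0.
\end{equation}
It remains to compare the two deformations.

\textbf{Case 1: $i=1$.} Here $\iota=\gamma_1$, so every $\dot{\gamma}_k$ is zero. Also $D_0$ restricts to $D$ on $V_v$. So the two deformations agree on $V_v$.

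\textbf{Case 2: $i=r$.} Here $\gamma_r=(v')^{-1}\iota$, so we may take $\dot{\gamma}_r \in V_{v'}$. For $k<r$, equation \eqref{orth} for the pair $\gamma_r \perp \gamma_k$ reads $E(\dot{\gamma}_r,\gamma_k)=E(x,\gamma_k)$. Since $E$ is nondegenerate on $V_{v'}$, we get $\dot{\gamma}_r=x$. Thus
$$\hat{E}(\hat{\gamma}_k,\hat{\gamma}_r)=E(\gamma_k,\gamma_r)+\eps E(\gamma_k,x) \qquad (k<r),$$
and the triangular list $\hat{\gamma}_1, \ldots, \hat{\gamma}_r$ has Gram matrix $E+\eps D$. So the $R$-linear map $\gamma_k \mapsto \hat{\gamma}_k$ carries the deformation by $D$ into the deformation by $D_0$, and it commutes with $W_v$. The two velocities of $x'$ therefore differ by $\lambda(x')x$, modulo $\RR x'$. Since $E(x,y)=0$, the lemma follows from \eqref{vanish}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Put $J=\supp_v x$, $J'=\supp_v x'$ and $\theta=E(\cdot,y)$. By Lemma~\ref{parabolic} we may shrink $v$ so that $J \cup J'$ is all of $\Pi_v=(\gamma_1,\ldots,\gamma_r)$.

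Suppose first that $J \cap J'$ is empty, or that it consists of a root $\gamma$ with $\theta(\gamma) \geq 0$. In the latter case, Lemma~\ref{stable}(2) in $v$ gives $E(x,\gamma) \leq 0$ and $E(x',\gamma) \leq 0$. Also $\gamma \neq \gamma_1$, because $E(x,\gamma_1)$ is the $\gamma_1$-coordinate of $x$. So, in either case, $\gamma_1$ lies in exactly one of the two supports. Exchanging $x$ and $x'$ if necessary, we may assume that $\gamma_1 \in J' \setminus J$.

We now have $E(x,\gamma_k) \leq 0$ for every $\gamma_k \in J'$, since this is automatic when $\gamma_k \notin J$. Let $D$ be as in Lemma~\ref{bend}(1). That lemma gives $\theta(\dot{x}')=0$. Lemma~\ref{monotone}, applied to $x'$ in $v$, then shows that $E(x,\gamma_k)=0$ for every $\gamma_k \in J'$. (For $k=1$ this holds because $\gamma_1 \notin J$.) By Corollary~\ref{zero} in $v$, we have $J' \subseteq \Pi_{vt_x}$. The roots of $J'$ occur in the same order in $\Pi_v$ and in $\Pi_{vt_x}$, because Corollary~\ref{large} shows that $E$ determines this order. The product of their reflections is therefore below $vt_x$, and it is above $x'$ by Lemma~\ref{parabolic}. So $x \perp x'$.

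Suppose instead that $J \cap J'=\{\gamma\}$ with $\theta(\gamma)<0$. Then Lemma~\ref{stable}(2) gives $E(\gamma,x) \leq 0$ and $E(\gamma,x') \leq 0$, so $\gamma \neq \gamma_r$. We may assume that $\gamma_r \in J' \setminus J$. Lemma~\ref{bend}(2) and Lemma~\ref{monotone} show that $E(\gamma_k,x)=0$ for every $\gamma_k \in J'$. The dual of Corollary~\ref{zero} gives $J' \subseteq \Pi_{t_xv}$, and we conclude as before that $x' \perp x$.
\end{proof}

\section{Completing the Proof}

We prove Theorem~\ref{Main} by induction on $n$, the cases $n \leq 2$ being clear. Let $n \geq 3$. By Corollary~\ref{large}, we may assume that every proper subinterval of $[1,c]$ is a lattice.

Define a \emph{square} to be a quadruple of positive roots $(x,x';y,y')$ with $x \perp y$, $x \perp y'$, $x' \perp y$ and $x' \perp y'$. Call it \emph{bad} if there is no $w$ with
$$x, x' \leq w \qquad \text{and} \qquad w \leq t_yc,\ t_{y'}c.$$
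The second condition can be written $y, y' \leq cw^{-1}$, so this notion is self-dual. It is also invariant under conjugation by $c$.

It is enough to show that there are no bad squares. Indeed, suppose there are none, and let $t$ and $t'$ be atoms. For each coatom $u$ above both, let $j_u$ be their join in $[1,u]$. Given two such coatoms, there is a $w$ with $t, t' \leq w \leq u, u'$. Then $j_u \leq u'$ and $j_{u'} \leq u$, so $j_u=j_{u'}$. This common value is the join of $t$ and $t'$ in $[1,c]$; if there is no such coatom, the join is $c$. Now argue as in \cite{BEZ}. Given $a, b \neq 1$, choose atoms $t \leq a$ and $t' \leq b$. Join $a$ with $t \vee t'$ in the lattice $[t,c]$, and join the result with $b$ in the lattice $[t',c]$. This gives the join of $a$ and $b$. A bounded poset of finite height with joins is a lattice.

Suppose, then, that bad squares exist. Let $\mu$ be the infimum of the heights of the roots which occur in them.

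Say that a bad square is \emph{reduced} if neither $x$ nor $x'$ has a splitting below both $t_yc$ and $t_{y'}c$, and neither $y$ nor $y'$ has a splitting below both $ct_x$ and $ct_{x'}$. Suppose that $x$ does have such a splitting $w_0$, with lower root $p$. Then $(p,x';y,y')$ is again bad. For if some $w$ worked for this new square, the join of $w$ and $w_0$ in $[t_p,c]$ would work for the old one. The other three roots are treated in the same way. By \eqref{drop}, every bad square can thus be changed into a reduced one without increasing any of its four heights. We will show that every root $z$ of a reduced bad square satisfies
\begin{equation} \label{goal}
h(z)^2 \geq \mu^2+1.
\end{equation}
The same bound then holds for all bad squares, contradicting the definition of $\mu$.

Fix a reduced bad square, and view it as a cycle $x$, $y$, $x'$, $y'$ of length four. Opposite roots are distinct. By Proposition~\ref{flag}, they are not related by $\perp$ in either order. Moreover, the four supports together contain every simple root. Otherwise, all four roots would lie below some $c_J \neq c$. By Proposition~\ref{flag}, the join of $t_x$ and $t_{x'}$ in $[1,c_J]$ would lie below $t_yc_J \leq t_yc$ and $t_{y'}c_J \leq t_{y'}c$, and the square would not be bad.

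Attach a coatom to each root $z$ of the square, namely $u_z=ct_z$ for $z \in \{x,x'\}$ and $u_z=t_zc$ for $z \in \{y,y'\}$. The two neighbors of $z$ lie below $u_z$; let $J_z$ and $J'_z$ be their supports in $u_z$. Let $T_z$ be the union of the ordinary supports of $z$ and its two neighbors. Since the square is reduced, Proposition~\ref{split} and its dual show that each of the $|\supp z|-1$ coordinates on $V_{u_z}$ which come from splittings of $z$ is nonzero on at least one neighbor. The other coordinates are the ordinary ones outside $\supp z$. Hence
$$|J_z \cup J'_z|=|T_z|-1.$$
Summing over the four roots, and using Corollary~\ref{count} on each of the four edges, we obtain
\begin{equation} \label{total}
\sum_z |J_z \cap J'_z| \;=\; 4+\sum_{\text{edges } zz'} |\supp z \cup \supp z'|-\sum_z |T_z| \;\leq\; 4.
\end{equation}
The inequality holds because $\supp z \cup \supp z'$ is contained in both $T_z$ and $T_{z'}$.

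Since the square is reduced, Proposition~\ref{split}(3) shows that, in $u_y$, the form $E(\cdot,y')$ is stable for $x$ and for $x'$. The conclusion of Proposition~\ref{key} fails for $x$ and $x'$, so its hypothesis on supports must fail. The same applies at $y'$ and, dually, at $x$ and $x'$. Thus no $J_z \cap J'_z$ is empty. By \eqref{total}, each of them consists of exactly one root, and by Proposition~\ref{key} again, this root is a neighbor of $z$.

Furthermore, equality holds in \eqref{total}, so the four sets $T_z$ coincide. They therefore contain every simple root, and $J_z \cup J'_z=\Pi_{u_z}$. We have shown that \emph{for each $z$, one neighbor of $z$ is simple in $u_z$ and the other has full support in $u_z$.}

Take $z=y$, and name the neighbors so that $x'$ is simple in $u_y$. The form $E(\cdot,y')$ vanishes on $x'$, so Lemma~\ref{stable}(2), applied to $x$ in $u_y$, gives $E(x,x') \leq 0$ and $E(x',x) \leq 0$. Both inequalities are strict, by Corollary~\ref{zero} and its dual. By Proposition~\ref{Euler}(2), neither $x$ nor $x'$ is projective. So $cx$ and $cx'$ are positive roots, and they occur in a bad square. Dually, the same is true of $c^{-1}y$ and $c^{-1}y'$. All of these roots have height at least $\mu$.

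Draw an arrow from each $z$ to the neighbor which has full support in $u_z$. No edge receives arrows in both directions, by Corollary~\ref{count} and the inequality $2(n-1)>n$. So the four arrows run around the cycle, and every root of the square is the head of an arrow. Lemma~\ref{height}, or its dual, now gives \eqref{goal} for each of them. This is the contradiction we wanted, and Theorem~\ref{Main} is proved.

\medskip

\textbf{Remark:} By (C), the theorem also says something about an arbitrary Coxeter group of finite rank. If $w \leq c$ and $[1,w]$ is not a lattice, then there are two distinct commuting reflections whose product lies below $w$. Such a pair is exactly what obstructs the deformations of Lemma~\ref{deform}.

\begin{thebibliography}{99}

\bibitem{Bes1} D. Bessis, \emph{The dual braid monoid}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003), 647--683.

\bibitem{Bes2} D. Bessis, \emph{A dual braid monoid for the free group}, J. Algebra \textbf{302} (2006), 55--69.

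\bibitem{BEZ} A. Bj\"orner, P. Edelman and G. Ziegler, \emph{Hyperplane arrangements with a lattice of regions}, Discrete Comput. Geom. \textbf{5} (1990), 263--288.

\bibitem{BDM} R. Boyd, M. Dougherty, J. McCammond, R. Morris-Wright, C. Postel-Vinay and M. Soergel, \emph{The geometry of the pure Hurwitz action}, \texttt{arXiv:2612.30982}.

\bibitem{BW} T. Brady and C. Watt, \emph{Non-crossing partition lattices in finite real reflection groups}, Trans. Amer. Math. Soc. \textbf{360} (2008), 1983--2005.

\bibitem{DPS} E. Delucchi, G. Paolini and M. Salvetti, \emph{Dual structures on Coxeter and Artin groups of rank three}, Geom. Topol. \textbf{28} (2024).

\bibitem{DW} H. Derksen and J. Weyman, \emph{The combinatorics of quiver representations}, Ann. Inst. Fourier \textbf{61} (2011), 1061--1131.

\bibitem{Dig1} F. Digne, \emph{Pr\'esentations duales des groupes de tresses de type affine $\tilde{A}$}, Comment. Math. Helv. \textbf{81} (2006), 23--47.

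\bibitem{Dig2} F. Digne, \emph{A Garside presentation for Artin--Tits groups of type $\tilde{C}_n$}, Ann. Inst. Fourier \textbf{62} (2012), 641--666.

\bibitem{Dy1} M. Dyer, \emph{Reflection subgroups of Coxeter systems}, J. Algebra \textbf{135} (1990), 57--73.

\bibitem{Dy2} M. Dyer, \emph{On minimal lengths of expressions of Coxeter group elements as products of reflections}, Proc. Amer. Math. Soc. \textbf{129} (2001), 2591--2595.

\bibitem{Gob} T. Gobet, \emph{Absolute moved spaces and noncrossing partition posets in arbitrary Coxeter groups}, \texttt{arXiv:2609.37867}.

\bibitem{Hum} J. Humphreys, \emph{Reflection Groups and Coxeter Groups}, Cambridge Univ. Press, 1990.

\bibitem{IS} K. Igusa and R. Schiffler, \emph{Exceptional sequences and clusters}, J. Algebra \textbf{323} (2010), 2183--2202.

\bibitem{McC} J. McCammond, \emph{Dual euclidean Artin groups and the failure of the lattice property}, J. Algebra \textbf{437} (2015), 308--343.

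\bibitem{OB} S. O'Brien, \emph{The dual Artin isomorphism for Artin groups of XL type}, \texttt{arXiv:2606.13296}.

\bibitem{Pao} G. Paolini, \emph{The dual approach to the $K(\pi,1)$ conjecture}, arXiv preprint, 2021.

\bibitem{PS} G. Paolini and M. Salvetti, \emph{Proof of the $K(\pi,1)$ conjecture for affine Artin groups}, Invent. Math. \textbf{224} (2021), 487--572.

\bibitem{RS} N. Reading and D. Speyer, \emph{Sortable elements in infinite Coxeter groups}, Trans. Amer. Math. Soc. \textbf{363} (2011), 699--761.

\bibitem{Rin} C. M. Ringel, \emph{Exceptional objects in hereditary categories}, An. \c{S}tiin\c{t}. Univ. Ovidius Constan\c{t}a Ser. Mat. \textbf{4} (1996), 150--158.

\bibitem{Spe} D. Speyer, \emph{Powers of Coxeter elements in infinite groups are reduced}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1295--1302.

\bibitem{Vin} E. B. Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR Izv. \textbf{5} (1971), 1083--1119.

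\bibitem{Weg} P. Wegener, \emph{Prefixes of Coxeter elements are Coxeter elements of the reflection subgroups they generate}, \texttt{arXiv:2610.19755}.

\end{thebibliography}

\end{document}
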